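\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\vac}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}

\title[Counterexamples to a Conjecture of Feigin-Loktev]{Counterexamples to a Conjecture of Feigin-Loktev from Deformations of Demazure Modules}
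\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Feigin and Loktev conjectured that the fusion product of irreducible representations of a simple Lie algebra is independent of the evaluation points.
We show that this is false for every simple Lie algebra of type $D$ or $E$, already at the level of graded characters.
In type $E_8$ it fails for four copies of the adjoint representation.
We write the tensor product as the Duflo-Serganova reduction of a larger module whose degeneration is flat, and then determine in which directions a relation of the degenerate module deforms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The fusion product of Feigin and Loktev \cite{FL} puts a grading on a tensor product of representations of a simple Lie algebra $\fg$, and so gives a $q$-analogue of tensor product multiplicities.
Its definition requires a choice of distinct complex numbers, one for each factor.
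Feigin and Loktev conjectured that the result does not depend on this choice.
The purpose of this paper is to disprove their conjecture.

\begin{thm}[Main result, Theorem \ref{thm:so8} and Corollary \ref{cor:DE}]
\label{thm:intro1}
Let $\fg$ be of type $D_r$ with $r\geq 4$, or of type $E_6$, $E_7$ or $E_8$.
There is a fusion product of fundamental representations of $\fg$ whose graded character depends on the evaluation points.
For $\fg=\fso_8$, the weight $(17,16,10,0)$ occurs in degree $145$ of
\begin{equation}
\label{eq:so8}
\mathbf{8}_v(y)*\mathbf{8}_s(x_1)*\dots*\mathbf{8}_s(x_{16})*\mathbf{8}_c(x_1')*\dots*\mathbf{8}_c(x_{16}')*\fg(z_1)*\fg(z_2)
\end{equation}
if and only if $z_1+z_2=2y$.
\end{thm}

Here $\mathbf{8}_v$, $\mathbf{8}_s$, $\mathbf{8}_c$ are the vector and the two half-spin representations, the evaluation point of each factor is written in parentheses, and the cyclic vectors are the highest weight vectors.
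The $32$ spinor factors are there to keep the proof short, and we have not tried to minimize their number.

The conjecture has been confirmed for many families.
These include $\fsl_2$ \cite{FF}, fundamental representations of $\fsl_{r+1}$ \cite{CL}, Demazure modules of a common level \cite{FoL,CV}, and Kirillov-Reshetikhin modules, first for graded characters \cite{AK,DK} and then for modules \cite{Naoi}.
Fusion products also appear in current work on the $N!/k$ conjecture \cite{KM}.
We know of no earlier counterexample with irreducible factors.

Our approach has a parallel in the proof of the Warnaar-Zudilin identities by Creutzig and Garner \cite{CG}, which builds on \cite{FS,Sto}.
They realize a principal subspace as the Duflo-Serganova reduction of a larger object that sits in a one-parameter family.
The comparison of characters then rests on a single question, namely whether the relations that survive the reduction deform.
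In their setting they all do.
A similar question arises for fusion products.
The adjoint representation is the reduction of a level one Demazure module with one odd vector adjoined, and tensor products of Demazure modules degenerate flatly \cite{FoL}.
This time there is a relation that deforms only along a hypersurface in the space of evaluation points.
In type $E_8$ this gives a counterexample with four equal factors.

\begin{thm}[Theorem \ref{thm:e8}]
\label{thm:intro2}
Let $\fg$ be of type $E_8$.
The multiplicity of the $3875$-dimensional representation in degrees $\geq 10$ of $\fg(z_1)*\fg(z_2)*\fg(z_3)*\fg(z_4)$ takes exactly two values.
It is larger by one when $\sum_{i<j}(z_i-z_j)^2=0$, for instance at $(1,i,-1,-i)$.
\end{thm}

The comparison between fusion powers of the adjoint representation and Demazure modules is due to E.~Feigin \cite{F08}.
Independence of the evaluation points for these powers is stated in \cite{F08,Rav} without restriction on the type, and Theorem \ref{thm:intro2} shows that $E_8$ must be excluded.
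An iterated twofold fusion product involves no parameters, so both theorems also show that fusion is not associative.
If graded cyclic $\fg[t]$-modules are allowed as factors, independence fails already for $\fsl_3$ (Proposition \ref{prop:sl3}).
We do not decide the conjecture for irreducible factors in types $A$, $B$, $C$, $F$ and $G$.

\section{Deformations of tensor products}
\label{sec:deformations}

In this section we recall fusion products and the one family of flat degenerations that we need.
Throughout, $\fg$ is simple and simply-laced, with Cartan subalgebra $\fh$ and highest root $\theta$.
We identify $\fh$ with $\fh^*$ by the invariant form with $(\theta|\theta)=2$.
Nodes of Dynkin diagrams are numbered as in Bourbaki.

\subsection{Fusion products}

For a $\fg[t]$-module $D$ and $z\in\C$, let $D(z)$ be the pullback of $D$ along $t\mapsto t+z$.
A $\fg$-module is regarded as a $\fg[t]$-module on which $t\fg[t]$ acts by zero.

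Let $D_1,\dots,D_n$ be finite-dimensional graded $\fg[t]$-modules, each generated by a highest weight vector, and let $z_1,\dots,z_n$ be distinct.
Then $W=D_1(z_1)\otimes\dots\otimes D_n(z_n)$ is generated by the product $\mathbf v$ of these vectors \cite{FL}.
Let $F_dW$ be the span of the vectors
\[
(a_1\otimes t^{k_1})\cdots(a_r\otimes t^{k_r})\,\mathbf v,\qquad a_i\in\fg,\quad k_1+\dots+k_r\leq d.
\]
The fusion product is the graded $\fg[t]$-module
\[
D_1(z_1)*\dots*D_n(z_n)=\gr W=\bigoplus_{d\geq 0}F_dW/F_{d-1}W.
\]
Two facts are immediate from the definition.
Translating all the $z_i$ by the same amount does not change $\gr W$.
If each $D_i$ is replaced by a quotient, the new filtration is the image of the old one.

\begin{lem}
\label{lem:levi}
Let $\fg'\subset\fg$ correspond to a connected subdiagram.
Let $V_i$ be irreducible $\fg$-modules of highest weights $\lambda_i$, and let $V_i'\subset V_i$ be the $\fg'$-module generated by the highest weight vector.
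If $\beta$ is a sum of simple roots of $\fg'$, then the fusion products of the $V_i$ and of the $V'_i$ have the same graded multiplicity in weight $\sum_i\lambda_i-\beta$.
\end{lem}

\begin{proof}
By the PBW theorem, $F_d$ is spanned by monomials in $\fn_-[t]$ of degree at most $d$ applied to $\mathbf v$.
A monomial of weight $-\beta$ involves only root vectors of $\fg'$.
\end{proof}

\subsection{Level one Demazure modules}

By the Frenkel-Kac construction \cite{FK}, the direct sum of the level one integrable highest weight $\widehat\fg$-modules is $\bigoplus_\nu\pi_\nu$, where $\nu$ runs over the integral weights.
The weight space $\pi_\nu=S(t^{-1}\fh[t^{-1}])e^\nu$ is a Fock space, and $e^\nu$ has conformal weight $|\nu|^2/2$.
For dominant $\lambda$ the Demazure module is $D(\lambda)=U(\fg[t])e^\lambda$.
Its component of degree $d$ has conformal weight $|\lambda|^2/2-d$.

\begin{eg}
If $\lambda$ is minuscule, then $D(\lambda)$ is the irreducible $\fg$-module $V(\lambda)$.
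The module $K:=D(\theta)$ is $\fg\oplus\C\vac$, where $\vac=e^0$ is the vacuum.
On $K(z)$ the action is
\begin{equation}
\label{eq:K}
(a\otimes f)\,b=f(z)[a,b]+f'(z)(a|b)\vac,\qquad (a\otimes f)\,\vac=0,
\end{equation}
for $a,b\in\fg$ and $f\in\C[t]$.
In particular $K(z)/\C\vac=\fg(z)$.
\end{eg}

\begin{thm}[Fourier-Littelmann \cite{FoL}]
\label{thm:FoL}
For dominant weights $\lambda_1,\dots,\lambda_n$ and any distinct $z_1,\dots,z_n$,
\[
D(\lambda_1)(z_1)*\dots*D(\lambda_n)(z_n)\simeq D(\lambda_1+\dots+\lambda_n)
\]
as graded $\fg[t]$-modules.
\end{thm}

This theorem lets us read off the filtration from the action of the commutative algebra $\cA=S(t\fh[t])$.
We grade $\cA$ by the power of $t$, and write $\cA_{\leq j}$ for the sum of its components of degree at most $j$.
The next lemma is close to a result of Zhu on torus-fixed subschemes \cite{Zhu}.

\begin{lem}
\label{lem:cyclic}
Let $W=\bigotimes_iD(\lambda_i)(z_i)$ and $\lambda=\sum_i\lambda_i$.
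Let $\mu$ be a weight of $W$, and put $d_\mu=(|\lambda|^2-|\mu|^2)/2$.
There is a functional $\phi$ on $W_\mu$ with the following properties.
\begin{enumerate}
\item The functionals on $W_\mu$ that vanish on $F_{d_\mu-j-1}W_\mu$ are exactly the $\phi\circ a$ with $a\in\cA_{\leq j}$.
\item If $X\subset W_\mu$ is an $\cA$-submodule, then $\phi\circ a$ vanishes on $X$ if and only if $aX=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The algebra $\cA$ acts on $\pi_\mu$ as the algebra of all constant coefficient differential operators.
Hence the graded dual of $\pi_\mu$ is generated over $\cA$ by the functional dual to $e^\mu$.
By Theorem \ref{thm:FoL}, $\gr W_\mu$ is a nonzero graded submodule of $\pi_\mu$.
Its top degree is therefore $d_\mu$, and its dual is generated by a functional of that degree.

Let $\phi$ be a nonzero functional on $W_\mu$ that vanishes on $F_{d_\mu-1}$.
For $a\in\cA_{\leq j}$, the functional $\phi\circ a$ vanishes on $F_{d_\mu-j-1}$.
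These functionals exhaust the dual of $F_{d_\mu-j}/F_{d_\mu-j-1}$, so (1) follows by induction on $j$.

For (2), suppose that $\phi(aX)=0$.
Then $\phi(baX)\subset\phi(aX)=0$ for all $b\in\cA$.
By (1) every functional on $W_\mu$ has the form $\phi\circ b$, so $aX=0$.
The converse is clear.
\end{proof}

\section{Duflo-Serganova reduction of fusion products}
\label{sec:DS}

We now pass from Demazure modules to adjoint representations; compare \cite[Section 3]{CG}.

\subsection{An action of $\fgl_{1|1}$}

Let $\mathsf K=K\oplus\C\xi$, where $\xi$ is an odd vector killed by $\fg[t]$.
Define odd operators by $\psi^+\xi=\vac$ and $\psi^-\vac=\xi$, both acting by zero on the remaining summands of $\fg\oplus\C\vac\oplus\C\xi$.
Their supercommutator $E$ is the projection onto $\C\vac\oplus\C\xi$.
Together with the parity operator, they define an action of $\fgl_{1|1}$ that commutes with $\fg$.
The operator $\psi^+$ commutes with all of $\fg[t]$, but $\psi^-$ does not.

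Let $M$ be a tensor product of modules $V(\omega)(x)$ with $\omega$ minuscule.
All evaluation points are assumed distinct.
Put
\[
W=M\otimes K(z_1)\otimes\dots\otimes K(z_n),\qquad N=N^{(1)}+\dots+N^{(n)}\subset W,
\]
where $N^{(i)}$ is obtained by replacing $K(z_i)$ by $\C\vac$.

\begin{lem}
\label{lem:DS}
The homology of $\psi^+$ on $M\otimes\mathsf K(z_1)\otimes\dots\otimes\mathsf K(z_n)$ is the $\fg[t]$-module
\[
V:=W/N=M\otimes\fg(z_1)\otimes\dots\otimes\fg(z_n).
\]
\end{lem}

\begin{proof}
The operator $\psi^-$ contracts the eigenspaces of $E$ with nonzero eigenvalue.
The homology is thus represented by the zero eigenspace, which lies in the part $W$ containing no $\xi$.
The image of $\psi^+$ meets $W$ in $N$.
\end{proof}

\subsection{The deformation problem}

The module $\gr W$ is independent of the points by Theorem \ref{thm:FoL}.
All dependence of $\gr V$ on the points therefore comes from the position of $N$ relative to the filtration.
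The next two statements measure this, and they hold for any submodule $N$ of a tensor product $W$ of Demazure modules.

\begin{lem}
\label{lem:rank}
Let $V=W/N$ and let $Y$ be an irreducible $\fg$-module.
Let $r$ be the rank of the restriction map
\[
\Hom_\fg(W/F_dW,Y)\longrightarrow\Hom_\fg(N,Y).
\]
Then $[V/F_dV:Y]=[W/F_dW:Y]-r$, and $[W/F_dW:Y]$ is independent of the points.
\end{lem}

\begin{proof}
Since $V/F_dV=W/(F_dW+N)$, the kernel of the restriction map is $\Hom_\fg(V/F_dV,Y)$.
The last assertion follows from Theorem \ref{thm:FoL}.
\end{proof}

For an $\cA$-module $X$, let $I_j(X)$ be the space of elements of $\cA_{\leq j}$ that annihilate $X$.
We call these the relations of $X$.

\begin{cor}
\label{cor:relations}
With the notation of Lemma \ref{lem:cyclic},
\[
\dim\,(V/F_{d_\mu-j-1}V)_\mu=\dim I_j(N_\mu)-\dim I_j(W_\mu),
\]
and $\dim I_j(W_\mu)$ is independent of the points.
\end{cor}

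\begin{proof}
By Lemma \ref{lem:cyclic}, the map $a\mapsto\phi\circ a$ identifies $\cA_{\leq j}/I_j(W_\mu)$ with the dual of $(W/F_{d_\mu-j-1}W)_\mu$.
The dimension of the latter is independent of the points.
The functionals that vanish on $N_\mu$ correspond to $I_j(N_\mu)/I_j(W_\mu)$.
\end{proof}

\begin{rmk}
A counterexample thus arises from any relation of $N_\mu$ that exists for special points and does not deform to general ones.
In the proof of the main theorem of \cite{CG}, the analogous step is to show that all the surviving relations deform.
\end{rmk}

\section{Graded multiplicities}
\label{sec:multiplicities}

In this section we apply Section \ref{sec:DS}, first to $\fso_8$ and then to $E_8$.

\subsection{Deforming the relations for $\fso_8$}

Let $\fg=\fso_8$, and write weights in the orthonormal basis $\epsilon_1,\dots,\epsilon_4$, so that $\theta=\epsilon_1+\epsilon_2$.
The weights of $\mathbf 8_v$ are $\pm\epsilon_i$.
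The weights of $\mathbf 8_s$ and $\mathbf 8_c$ are $\frac12(\pm1,\pm1,\pm1,\pm1)$, with an even and an odd number of minus signs respectively.
After a translation we may take $y=0$.
We set
\[
M=\mathbf 8_v(0)\otimes\bigotimes_{i=1}^{16}\mathbf 8_s(x_i)\otimes\bigotimes_{i=1}^{16}\mathbf 8_c(x_i'),\qquad \mu=(17,16,10,0).
\]

For $\eta\in\fh$ define a power series with coefficients in $\cA$ by
\[
G_\eta(s)=\exp\Big(\sum_{k\geq1}(\eta\otimes t^k)\,\frac{s^k}{k}\Big).
\]
It acts on a tensor product as the product of its actions on the factors.
Let $\Pi(s)=\prod_{i}(1-x_is)^{1/2}(1-x_i's)^{1/2}$, and put
\[
A(s)=\Pi(s)G_{\epsilon_1}(s)=1+\sum_{k\geq1}A_ks^k,\qquad
C(s)=\Pi(s)G_{\epsilon_2}(s)=1+\sum_{k\geq1}C_ks^k.
\]
We also put $p_k^\pm=(\epsilon_3\pm\epsilon_4)\otimes t^k$.
The elements $A_k,C_k,p_k^\pm$ freely generate $\cA$.
If they are given weight $k$, the monomials of weight at most $j$ form a basis of $\cA_{\leq j}$.

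The following degree bounds are of the kind used in \cite{KTWWY}.

\begin{lem}
\label{lem:degree}
On $(M\otimes K(z))_\mu$, the series
\[
(1-zs)A(s),\qquad (1-zs)C(s),\qquad (1-zs)^2A(s)C(s)
\]
act as polynomials in $s$ of degrees at most $1$, $2$ and $2$ respectively.
\end{lem}

\begin{proof}
Let $\eta$ be $\epsilon_1$, $\epsilon_2$ or $\epsilon_1+\epsilon_2$.
Consider one tensor factor, placed at a point $x$, and let $m$ be the largest value of $(\eta|\nu)$ over its weights $\nu$.
We claim that $(1-xs)^mG_\eta(s)$ acts on its $\nu$-weight space as a polynomial of degree at most $m-(\eta|\nu)$.

For $\nu\neq0$ it acts by the scalar $(1-xs)^{m-(\eta|\nu)}$.
The weight $\nu=0$ occurs only in $K(z)$, where $m\geq1$.
There Eq.~\eqref{eq:K} gives $G_\eta(s)=1+\frac{s}{1-zs}\,n_\eta$, where $n_\eta h=(\eta|h)\vac$ for $h\in\fh$ and $n_\eta\vac=0$.
This proves the claim.

The three series in the statement are the products of these expressions over all factors, since $1-xs=1$ for the factor $\mathbf 8_v(0)$.
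The sums of the numbers $m$ are $18$, $18$, $35$, and the values of $(\eta|\mu)$ are $17$, $16$, $33$.
\end{proof}

It follows that $(M\otimes K(z))_\mu$ is annihilated by
\begin{equation}
\label{eq:R}
\begin{aligned}
R_1(z)&=A_2-zA_1, & R_2(z)&=A_3-zA_2,\\
R_3(z)&=C_3-zC_2, & R_4(z)&=(A_1-z)(C_2-zC_1).
\end{aligned}
\end{equation}
The first three come from the first two bounds.
Given those, $R_4(z)$ acts as the coefficient of $s^3$ in $(1-zs)^2A(s)C(s)$.

\begin{lem}
\label{lem:I3}
The space $I_3\big((M\otimes K(z))_\mu\big)$ is spanned by $\cA_{\leq1}R_1(z)$ together with $R_2(z)$, $R_3(z)$ and $R_4(z)$.
\end{lem}

\begin{proof}
Let $F$ lie in this space.
After subtracting elements of $\cA_{\leq1}R_1+\C R_2+\C R_3$, we may assume that $F$ does not involve $A_2$, $A_3$ or $C_3$.
Introduce variables $u,v_1,v_2$ by
\[
A_1=z-u,\qquad C_1=z-v_1-v_2,\qquad C_2=zC_1+v_1v_2 .
\]
This corresponds to writing $(1-zs)A=1-us$ and $(1-zs)C=(1-v_1s)(1-v_2s)$.
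The substitution is injective.
It turns $F$ into a polynomial $\widetilde F(u,v_1,v_2;p^\pm)$ that is symmetric in $v_1,v_2$ and has weighted degree at most $3$.
It turns $R_4$ into $-uv_1v_2$.

We evaluate $F$ on eigenvectors of $\cA$.
Split the $x_i$ into four blocks of four, and choose points $b_1,\dots,b_4$, one from each block.
Choose $b_1',\dots,b_4'$ from the $x_i'$ in the same way.
Consider two tensor products of weight vectors, whose weights are as follows.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|cc}
\text{factor}&\text{type I}&\text{type II}\\ \hline
\mathbf 8_v(0)&\epsilon_2&\epsilon_1\\
\mathbf 8_s(b_1)&\tfrac12(1,-1,1,-1)&\tfrac12(-1,1,1,-1)\\
\mathbf 8_c(b_1')&\tfrac12(1,-1,1,1)&\tfrac12(1,-1,1,1)\\
\mathbf 8_s(b_j),\ j=2,3,4&\tfrac12(1,1,-1,-1)&\tfrac12(1,1,-1,-1)\\
\mathbf 8_c(b_j'),\ j=2,3,4&\tfrac12(1,1,-1,1)&\tfrac12(1,1,-1,1)
\end{array}
\]
In all other factors, including $K(z)$, we take the highest weight vector.
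Both products have weight $\mu$.

The triple $(u,v_1,v_2)$ takes the value $(0,b_1,b_1')$ in type I and $(b_1,0,b_1')$ in type II.
In both types, $p_k^+$ and $p_k^-$ act by
\[
-2(b_2^k+b_3^k+b_4^k)\qquad\text{and}\qquad-2(b_2'^k+b_3'^k+b_4'^k),
\]
each plus a polynomial of degree at most $k$ in $b_1,b_1'$.

For each type, the eigenvalue of $F$ is thus a polynomial of degree at most $3$ in the eight variables $b_j,b_j'$.
It vanishes on a product of eight sets of size four, so it vanishes identically.
The first three power sums of three variables are algebraically independent.
Hence $\widetilde F$ vanishes identically on $u=0$ and on $v_1=0$, and by symmetry on $v_2=0$.
So $\widetilde F$ is a constant multiple of $uv_1v_2$, and $F$ is a constant multiple of $R_4$.
\end{proof}

Now take $W=M\otimes K(z_1)\otimes K(z_2)$, and let $N\subset W$ be as in Section \ref{sec:DS}.

\begin{lem}
\label{lem:intersection}
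We have $I_2(N_\mu)=0$.
The space $I_3(N_\mu)$ has dimension $2$ if $z_1+z_2=0$, and dimension $1$ otherwise.
\end{lem}

\begin{proof}
The two summands of $N$ are isomorphic to $M\otimes K(z_1)$ and $M\otimes K(z_2)$.
So $I_3(N_\mu)$ is the intersection of the spaces in Lemma \ref{lem:I3} for $z=z_1$ and $z=z_2$.

A general element of such a space is $(\ell+e)R_1+\alpha R_2+\gamma R_3+\kappa R_4$, where $\ell$ is a linear form in $A_1,C_1,p_1^\pm$ and $e,\alpha,\gamma,\kappa\in\C$.
It expands to
\begin{multline*}
\big[\ell A_2+\alpha A_3+\gamma C_3+\kappa A_1C_2\big]-z(\ell+\kappa C_1)A_1-z(\gamma+\kappa)C_2\\
+\kappa z^2C_1+(e-\alpha z)A_2-ezA_1 .
\end{multline*}
Suppose that this expression for $(z_1,e_1)$ equals one for $(z_2,e_2)$.
The bracket is the part of weight $3$, so $\ell,\alpha,\gamma,\kappa$ agree on the two sides.
As $z_1\neq z_2$, the remaining terms agree exactly when
\[
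\ell=-\kappa C_1,\qquad\gamma=-\kappa,\qquad\kappa(z_1+z_2)=0,\qquad e_1=-\alpha z_2,\qquad e_2=-\alpha z_1 .
\]
Thus $\alpha$ is free, and $\kappa$ is free if $z_1+z_2=0$ and is zero otherwise.
An element with $\alpha=\kappa=0$ vanishes, which gives $I_2(N_\mu)=0$.
\end{proof}

\begin{rmk}
The exceptional relation is
\[
R_4(z)-R_3(z)-C_1R_1(z)=A_1C_2-A_2C_1-C_3+z^2C_1 .
\]
It is even in $z$, so it holds on $M\otimes K(z)$ and on $M\otimes K(-z)$.
The square of $z$ comes from $R_4$, and so ultimately from the coefficient $2$ of $\alpha_2$ in $\theta$.
\end{rmk}

\subsection{The main theorem}

\begin{thm}
\label{thm:so8}
Consider the weight $\mu=(17,16,10,0)$ in the fusion product \eqref{eq:so8}.
It does not occur in degrees greater than $145$.
Its multiplicity in degree $145$ is $1$ if $z_1+z_2=2y$, and $0$ otherwise.
\end{thm}

\begin{proof}
Take $y=0$.
The highest weight of $W$ is $\lambda=(19,18,16,0)$, so $d_\mu=(941-645)/2=148$.
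Since $I_2(N_\mu)=0$, Corollary \ref{cor:relations} with $j=2$ gives $F_{145}V_\mu=V_\mu$.

The proof of Lemma \ref{lem:degree} shows that $(1-z_1s)(1-z_2s)A(s)$ acts on $W_\mu$ as a polynomial of degree at most $19-17=2$.
Hence $A_3-(z_1+z_2)A_2+z_1z_2A_1$ lies in $I_3(W_\mu)$.
When $z_1+z_2\neq0$, the inclusion $I_3(W_\mu)\subset I_3(N_\mu)$ and Lemma \ref{lem:intersection} give $\dim I_3(W_\mu)=1$.
By Corollary \ref{cor:relations} this dimension is $1$ for all choices of points.
The same corollary with $j=3$ now gives
\[
\dim\,(V/F_{144}V)_\mu=\dim I_3(N_\mu)-1,
\]
and Lemma \ref{lem:intersection} completes the proof.
\end{proof}

\begin{cor}
\label{cor:DE}
For every $\fg$ of type $D_r$ with $r\geq4$, $E_6$, $E_7$ or $E_8$, there is a fusion product of $35$ fundamental representations whose graded character depends on the evaluation points.
\end{cor}

\begin{proof}
The Dynkin diagram of $\fg$ contains that of $D_4$.
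Apply Lemma \ref{lem:levi} to the fundamental representations attached to this subdiagram.
\end{proof}

The same computation applies to $\fsl_3$ if we allow factors that are not irreducible.
The module $K'=D(3\omega_2)$ contains the trivial submodule $\C\vac$, and we put $\overline K'=K'/\C\vac$.

\begin{prop}
\label{prop:sl3}
For $\fg=\fsl_3$, the graded character of
\[
V(\omega_1)(y)*V(\omega_2)(x_1)*\dots*V(\omega_2)(x_8)*\overline K'(z_1)*\overline K'(z_2)
\]
when $z_1+z_2=2y$ differs from its graded character when $z_1+z_2\neq2y$.
\end{prop}

\begin{proof}
Take $y=0$, $\epsilon_1=\omega_1$, $\epsilon_2=\omega_2-\omega_1$ and $\mu=\omega_1+8\omega_2$.
Let $M$ be the product of the first nine factors, and replace $K$ by $K'$.
Define $A$ and $C$ using $\Pi(s)=\prod_i(1-x_is)^{1/3}$.
Their coefficients now generate $\cA$.

The claim in the proof of Lemma \ref{lem:degree} holds for a product of three modules $V(\omega_2)(x)$.
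By Theorem \ref{thm:FoL}, taking leading terms shows that it holds for $K'(0)$.
It then holds for $K'(z)$, because $G_\eta(s)$ acts on the $\nu$-weight space of $K'(z)$ as $(1-zs)^{-(\eta|\nu)}G_\eta\big(s/(1-zs)\big)$ acts on that of $K'(0)$.
The values of $m$ for $K'$ are $1,1,2$, as for $K$, and the resulting degree bounds are again $1,2,2$.

In Lemma \ref{lem:I3}, choose $b_1$ and $b_1'$ from two blocks of four.
Give the factors at $0,b_1,b_1'$ the weights $(\epsilon_2,-\epsilon_2,-\epsilon_2)$ in type I and $(\epsilon_1,-\epsilon_1,-\epsilon_2)$ in type II.
The values of $(u,v_1,v_2)$ are the same as before, so Lemmas \ref{lem:I3} and \ref{lem:intersection} hold unchanged.
Now apply Corollary \ref{cor:relations} with $j=3$.
\end{proof}

\subsection{Four adjoint representations of $E_8$}
\label{sec:e8}

Let $\fg$ be of type $E_8$, and let $Y=V(\omega_1)$, of dimension $3875$.
Let $L=\bigoplus_mL_{[m]}$ be the level one vertex operator algebra, graded by conformal weight.
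Then $K=L_{[0]}\oplus L_{[1]}$.
We take $W=K(z_1)\otimes\dots\otimes K(z_4)$, and describe functionals on $W$ by correlation functions, in the spirit of \cite{FS}.

Matrix coefficients of products of currents applied to $\vac$ are rational functions with poles only on the diagonals.
We may therefore define
\[
\Psi:W\to\prod_mL_{[m]},\qquad a_1\otimes\dots\otimes a_4\mapsto a_1(z_1)\cdots a_4(z_4)\vac .
\]
By Eq.~\eqref{eq:K} and the commutation relations of the currents, $\Psi$ is a map of $\fg[t]$-modules.

\begin{lem}
\label{lem:Psi}
The subspace $F_dW$ consists of the vectors whose image under $\Psi$ has no component of conformal weight less than $16-d$.
\end{lem}

\begin{proof}
By the Frenkel-Kac formula, the lowest component of $\Psi(\mathbf v)$ is a nonzero multiple of $\prod_{i<j}(z_i-z_j)^2e^{4\theta}$, which lies in $L_{[16]}$.
So $\Psi(F_dW)$ lies in conformal weights $\geq16-d$, and $\Psi$ induces a surjection $\gr W\to D(4\theta)$.
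The two sides have the same dimension by Theorem \ref{thm:FoL}, so this map is injective.
\end{proof}

Put $\cH_m=\Hom_\fg(L_{[m]},Y)$.
By Lemma \ref{lem:Psi}, every element of $\Hom_\fg(W/F_9W,Y)$ has the form $\phi\circ\Psi$ with $\phi\in\bigoplus_{m\leq6}\cH_m$, and conversely.
The restriction of $\phi\circ\Psi$ to $N$ consists of the correlation functions of at most three currents, evaluated at subsets of $\{z_1,\dots,z_4\}$.
We describe these functions using Lemma \ref{lem:e8}, which also provides the symmetric map $T:\fg\otimes\fg\to Y$.

Let $\phi\in\cH_m$.
Its zero- and one-point functions vanish, because $Y$ is neither trivial nor adjoint.
The operator product expansion then shows that the two-point function has no pole, so
\[
\phi\big(a(x_1)b(x_2)\vac\big)=s_\phi(x_1,x_2)\,T(a,b)
\]
for a symmetric polynomial $s_\phi$ of degree $m-2$.
The three-point function has at most a simple pole at $x_1=x_2$, with residue $s_\phi(x_2,x_3)T([a,b],c)$, and similarly for the other pairs.
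By Lemma \ref{lem:e8} and the symmetry of correlation functions,
\begin{equation}
\label{eq:three}
\phi\big(a(x_1)b(x_2)c(x_3)\vac\big)=\frac{\tau_\phi(x_1,x_2;x_3)}{x_1-x_2}\,T([a,b],c)+\text{cyclic rotations}.
\end{equation}
Here $\tau_\phi$ is a homogeneous polynomial of degree $m-2$ that is symmetric in $x_1,x_2$.

We regard $\tau_\phi$ as an element of the graded ring $\cR=\C[u,v,\Delta]$, where
\[
u=\tfrac12(x_1+x_2),\qquad v=x_3,\qquad\Delta=\tfrac14(x_1-x_2)^2 .
\]
Then $\tau_\phi|_{\Delta=0}=s_\phi(u,v)$.
Let $\cT\subset\cR$ be the span of the $\tau_\phi$ with $m\leq6$.
This is a graded subspace that does not depend on the $z_i$.

Translate the points so that $\sum_iz_i=0$, and write
\[
f(t)=\prod_i(t-z_i)=t^4+a_2t^2+a_3t+a_4 .
\]
We call \emph{pairs} the six points $(u,v)=(z_i,z_j)$ with $i<j$.
We call \emph{flags} the twelve points $(u,v,\Delta)$ given by $(x_1,x_2,x_3)=(z_i,z_j,z_k)$ with $i<j$ and $k\neq i,j$.
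The number $r$ of Lemma \ref{lem:rank}, for $d=9$, is the rank of the map
\begin{equation}
\label{eq:eval}
\cT\to\C^6\oplus\C^{12},\qquad\tau\mapsto\big(\tau|_{\Delta=0}\text{ on pairs},\ \tau\text{ on flags}\big).
\end{equation}

\begin{prop}
\label{prop:image}
The first component of \eqref{eq:eval} is surjective.
The second component maps its kernel onto the restriction of $\Delta(\cR_1\oplus\cR_2)$ to the flags.
\end{prop}

The proof is a short computation with the Virasoro algebra and is given in Appendix \ref{app:ward}.
The essential point is that $\Delta\cR_0$ is missing from the statement.

\begin{thm}
\label{thm:e8}
There is an integer $c$, independent of the $z_i$, such that the multiplicity of $Y$ in degrees $\geq10$ of $\fg(z_1)*\dots*\fg(z_4)$ is $c+1$ if $\sum_{i<j}(z_i-z_j)^2=0$, and is $c$ otherwise.
\end{thm}

\begin{proof}
At a flag we have
\begin{equation}
\label{eq:factor}
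f(t)=\big((t-u)^2-\Delta\big)(t-v)(t+2u+v).
\end{equation}
Comparing coefficients of $t^2$ shows that $\sigma+a_2$ vanishes on the flags, where
\[
\sigma=3u^2+2uv+v^2+\Delta .
\]

The functions on the free orbit $S_4\cdot(z_1,\dots,z_4)$, filtered by degree, have the coinvariant algebra of $S_4$ as their associated graded.
Its $S_2$-invariants have Hilbert series
\[
(1+q+q^2)(1+q+q^2+q^3)=1+2q+3q^2+\cdots .
\]
So the seven-dimensional space $\cR_0\oplus\cR_1\oplus\cR_2$ restricts to a six-dimensional space of functions on the flags.
The kernel is therefore spanned by $\sigma+a_2$.

It follows that the restriction of $\cR_1\oplus\cR_2$ has dimension $5$ if $a_2=0$, and dimension $6$ otherwise.
Since $\Delta$ does not vanish at any flag, Proposition \ref{prop:image} gives $r=11$ in the first case and $r=12$ in the second.
Finally $\sum_{i<j}(z_i-z_j)^2=-8a_2$, and the theorem follows from Lemma \ref{lem:rank}.
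\end{proof}

\appendix

\section{Some background on $E_8$}
\label{app:e8}

We keep the notation of Section \ref{sec:e8}.
We use the decompositions \cite{Slansky}
\begin{align*}
\mathbf{248}\otimes\mathbf{248}&=(\mathbf 1\oplus\mathbf{3875}\oplus\mathbf{27000})_{\rm sym}\oplus(\mathbf{248}\oplus\mathbf{30380})_{\rm alt},\\
\mathbf{248}\otimes\mathbf{3875}&=\mathbf{248}\oplus\mathbf{3875}\oplus\mathbf{30380}\oplus\mathbf{147250}\oplus\mathbf{779247}.
\end{align*}

\begin{lem}
\label{lem:e8}
\begin{enumerate}
\item The space $\Hom_\fg(\fg^{\otimes2},Y)$ is spanned by a symmetric map $T$.
\item The maps $T([a,b],c)$, $T([b,c],a)$, $T([c,a],b)$ form a basis of $\Hom_\fg(\fg^{\otimes3},Y)$.
\item We have $\sum_m(\dim\cH_m)\,q^m=q^2+q^3+2q^4+O(q^5)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is read off from the first decomposition.

The two decompositions have three constituents in common, so the space in (2) has dimension $3$.
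Since $|\omega_1|^2=4$, the weight $\omega_1$ of $\fg\otimes\fg$ is spanned by tensors $e_\alpha\otimes e_\beta$ with $\alpha,\beta$ orthogonal roots.
Choose one with $T(e_\alpha,e_\beta)\neq0$.
On $(a,b,c)=(h,e_\alpha,e_\beta)$ with $h\in\fh$, the three maps take the values $\alpha(h)$, $0$ and $-\beta(h)$ times $T(e_\alpha,e_\beta)$.
In any linear relation among them, the first and third coefficients therefore vanish.
By cyclic symmetry so does the second.

For (3), the weight $\nu$ of $L$ has graded dimension $q^{|\nu|^2/2}\prod_{k\geq1}(1-q^k)^{-8}$.
The Weyl character and denominator formulas give
\[
\sum_m(\dim\cH_m)\,q^m
=\frac{\sum_{w}\det(w)\,q^{|\omega_1+\rho-w\rho|^2/2}}{\prod_{k\geq1}(1-q^k)^8}
=\frac{q^2\prod_{\alpha>0}\big(1-q^{(\omega_1+\rho|\alpha)}\big)}{\prod_{k\geq1}(1-q^k)^8}.
\]
Removing the first node of $E_8$ leaves $D_7$.
The exponent $(\omega_1+\rho|\alpha)$ equals $1$ for the seven simple roots of $D_7$.
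It equals $2$ for $\alpha_1$ and for the six roots of $D_7$ of height two.
The series is thus $q^2(1-q)^{-1}(1-q^2)^{-1}(1+O(q^3))$.
\end{proof}

\section{Virasoro descendants of the three-point function}
\label{app:ward}

In this appendix we prove Proposition \ref{prop:image}.
Write $P_k=u^k+v^k$.

\subsection{Elements of $\cT$}

The Virasoro operators $\mathsf L_k$ commute with $\fg$, so $\phi\mapsto\phi\circ\mathsf L_k$ maps $\cH_m$ to $\cH_{m+k}$.
For $k\geq1$ we have $\mathsf L_k\vac=0$ and
\[
[\mathsf L_k,a(x)]=\big(x^{k+1}\partial_x+(k+1)x^k\big)a(x).
\]
By Eq.~\eqref{eq:three}, it follows that $\tau_{\phi\circ\mathsf L_k}=\cD_k\tau_\phi$, where
\[
\cD_k=\sum_{i=1}^3\big(x_i^{k+1}\partial_{x_i}+(k+1)x_i^k\big)-\frac{x_1^{k+1}-x_2^{k+1}}{x_1-x_2}.
\]
In the coordinates $u,v,\Delta$ this gives
\begin{align*}
\cD_1&=(u^2+\Delta)\partial_u+v^2\partial_v+4u\Delta\,\partial_\Delta+2P_1,\\
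\cD_2&=(u^3+3u\Delta)\partial_u+v^3\partial_v+2\Delta(3u^2+\Delta)\partial_\Delta+3P_2+5\Delta .
\end{align*}

The space $L_{[2]}$ is spanned by the vectors $a_{-1}b_{-1}\vac$ and $a_{-2}\vac$.
A nonzero $\phi\in\cH_2$ thus has $s_\phi\neq0$, and so $1\in\cT$.
Applying the $\cD_k$, we obtain the following elements of $\cT$.
\begin{alignat*}{2}
\tau_1&=\tfrac12\cD_11&&=P_1,\\
\tau_2&=\tfrac13\cD_21&&=P_2+\tfrac53\Delta,\\
\tau_3&=\tfrac14\cD_31&&=P_3+5u\Delta,\\
\tau_4&=\tfrac15\cD_41&&=P_4+10u^2\Delta+\tfrac95\Delta^2,\\
\tau_{11}&=\tfrac12(\cD_1\tau_1-\tau_2)&&=P_1^2-\tfrac13\Delta,\\
\tau_{21}&=\tfrac12\cD_1\tau_2-\tau_3&&=P_1P_2+(u+\tfrac53v)\Delta,\\
\tau_{111}&=\tfrac12\cD_1\tau_{11}-\tau_{21}&&=P_1^3-P_1\Delta,\\
\tau_{31}&=\tfrac12(\cD_1\tau_3-3\tau_4)&&=P_1P_3+(4u^2+5uv)\Delta-\tfrac15\Delta^2,\\
\tau_{22}&=\tfrac13(\cD_2\tau_2-2\tau_4)&&=P_2^2+(2u^2+\tfrac{10}3v^2)\Delta+\tfrac{121}{45}\Delta^2,\\
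\tau_{211}&=\tfrac13(\cD_2\tau_{11}-2\tau_{31})&&=P_1^2P_2+(2uv+\tfrac43v^2)\Delta-\tfrac{29}{45}\Delta^2,\\
\tau_{1111}&=\tfrac12(\cD_1\tau_{111}-3\tau_{211})&&=P_1^4-2P_1^2\Delta+\tfrac7{15}\Delta^2 .
\end{alignat*}

By Lemma \ref{lem:e8}(3), $\dim\cH_4=2$.
The degree two part of $\cT$ is therefore spanned by $\tau_2$ and $\tau_{11}$, and it does not contain $\Delta$.
As $\cT$ is graded and lies in degrees at most $4$, we get
\begin{equation}
\label{eq:missing}
\cT\cap\Delta\cR\subset\Delta(\cR_1\oplus\cR_2).
\end{equation}
On the other hand, $\cT\cap\Delta\cR$ contains
\begin{equation}
\label{eq:pure}
\begin{aligned}
\tau_{111}-3\tau_{21}+2\tau_3&=6\Delta\,(u-v),\\
\tau_{1111}-3\tau_{211}+2\tau_{31}&=2\Delta\,(3u^2-3v^2+\Delta),\\
\tau_{1111}-6\tau_{211}+3\tau_{22}+8\tau_{31}-6\tau_4&=24\Delta\,(uv-u^2).
\end{aligned}
\end{equation}

\subsection{Evaluation at pairs and flags}

\begin{proof}[Proof of Proposition \ref{prop:image}]
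By the list above, setting $\Delta=0$ maps $\cT$ onto the nine-dimensional space of symmetric polynomials in $u,v$ of degree at most $4$.
This space surjects onto the functions on the pairs.
For example, $(u-z_3)(v-z_3)(u-z_4)(v-z_4)$ vanishes at every pair except $(z_1,z_2)$.
This proves the first assertion.

The symmetric polynomials of degree at most $4$ that vanish on the pairs thus form a three-dimensional space.
A basis is
\[
\frac{f(u)-f(v)}{u-v},\qquad P_1\,\frac{f(u)-f(v)}{u-v},\qquad f(u)+f(v),
\]
since the leading terms $P_1P_2$, $P_1^2P_2$, $P_4$ are linearly independent.
These polynomials are the values at $\Delta=0$ of
\begin{align*}
\rho_1&=\tau_{21}+a_2\tau_1+a_3,\\
\rho_2&=\tau_{211}+a_2\tau_{11}+a_3\tau_1,\\
\rho_3&=\tau_4+a_2\tau_2+a_3\tau_1+2a_4 .
\end{align*}
The kernel of the first component of \eqref{eq:eval} is therefore spanned by $\rho_1,\rho_2,\rho_3$ and $\cT\cap\Delta\cR$.

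At a flag, Eq.~\eqref{eq:factor} gives
\[
f(v)=0,\qquad\frac{f(u)-f(v)}{u-v}=-\Delta(3u+v),\qquad a_2=-\sigma .
\]
Substituting, we find that on the flags
\begin{equation}
\label{eq:mixed}
\begin{aligned}
\rho_1&=\Delta\,\big(-2u+\tfrac23v\big),\\
\rho_2&=\Delta\,\big(-2u^2-\tfrac43uv+\tfrac23v^2-\tfrac{14}{45}\Delta\big),\\
\rho_3&=\Delta\,\big(2u^2-\tfrac43uv-\tfrac23v^2+\tfrac2{15}\Delta\big).
\end{aligned}
\end{equation}
Together with Eq.~\eqref{eq:missing}, this shows that the image of the kernel lies in the restriction of $\Delta(\cR_1\oplus\cR_2)$.

For the reverse inclusion, consider the polynomials in parentheses in Eqs.~\eqref{eq:pure} and \eqref{eq:mixed}.
The two of degree one clearly span $\cR_1$.
One of those of degree two is $uv-u^2$.
Modulo this element, the other three have coordinates
\[
(3,-3,1),\qquad\big(-\tfrac{10}3,\tfrac23,-\tfrac{14}{45}\big),\qquad\big(\tfrac23,-\tfrac23,\tfrac2{15}\big)
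\]
in the basis $u^2,v^2,\Delta$.
The third minus $\frac29$ times the first is $(0,0,-\frac4{45})$, and $(3,-3)$ is not proportional to $(-\frac{10}3,\frac23)$.
The four polynomials of degree two therefore span $\cR_2$.
\end{proof}

\end{document}
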